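\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem*{restated}{Theorem \ref{Main}, generic form}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\BC}{\mathbb C}\newcommand{\BH}{\mathbb H}\newcommand{\BR}{\mathbb R}
\newcommand{\BD}{\mathbb D}\newcommand{\BZ}{\mathbb Z}
\newcommand{\CC}{\mathcal C}\newcommand{\CF}{\mathcal F}\newcommand{\CP}{\mathcal P}
\newcommand{\CT}{\mathcal T}\newcommand{\PML}{\mathcal{PML}}
\DeclareMathOperator{\Mod}{Mod}\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}

\title{Extending groups of mapping classes into $3$-manifolds}
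\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
If every element of a group of mapping classes has a power that extends to some handlebody, then a finite index subgroup extends to a single handlebody. We prove this, along with the same principle for every compact orientable $3$-manifold. We also show that on every flat surface almost no direction is a limit of meridians, and that every non-isotrivial algebraic family of curves of genus at least two has a monodromy element no power of which bounds.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed oriented surface, possibly disconnected and with no sphere components, and let $\Mod(\Sigma)$ be the product of the mapping class groups of its components. A \emph{filling} of $\Sigma$ is a compact oriented $3$-manifold $M$ together with an identification $\partial M=\Sigma$. The mapping classes that extend to homeomorphisms of $M$ form a subgroup $E(M)\subset\Mod(\Sigma)$. Changing the identification by $c\in\Mod(\Sigma)$ gives a new filling $cM$, with $E(cM)=cE(M)c^{-1}$.

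Much is known about when a single mapping class extends. Our main theorem reduces the extension problem for an arbitrary group, up to finite index, to the problem for one of its elements.

\begin{theorem}\label{Main}
Every subgroup $\Gamma\subset\Mod(\Sigma)$ contains an element $f$ with the following property. If $M$ is any filling of $\Sigma$ to which a power of $f$ extends, then a finite index subgroup of $\Gamma$ is conjugate in $\Mod(\Sigma)$ into $E(M)$.
\end{theorem}

Powers are always positive. The group $\Gamma$ may be reducible or infinitely generated, and $f$ does not depend on $M$. An immediate consequence is a local-to-global principle.

\begin{corollary}\label{localglobal}
Let $\Gamma\subset\Mod(\Sigma)$. If every element of $\Gamma$ has a power that extends to some handlebody, then there is one handlebody to which a finite index subgroup of $\Gamma$ extends. The same holds with `filling' in place of `handlebody'.
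\end{corollary}

For instance, applying this to a disjoint union shows that two actions of a group by mapping classes become cobordant on a finite index subgroup exactly when every element has a power whose two images are cobordant, in the sense of Bonahon \cite{Bonahon}.

Now let $\Sigma$ be connected of genus at least $2$, and suppose that it is a compressible boundary component of a compact, orientable, irreducible $3$-manifold $M$. Write $\Lambda(M)\subset\PML(\Sigma)$ for the closure of the set of meridians. Biringer, Johnson and Minsky \cite{BJM} proved that the attracting lamination $\lambda_+(f)$ of a pseudo-Anosov map belongs to $\Lambda(M)$ exactly when a power of $f$ extends to a nontrivial compression body $C\subset M$ with exterior boundary $\Sigma$. Say that a group \emph{partially extends} to $M$ if all its elements extend to the same such $C$. Let $\Lambda(\Gamma)\subset\PML(\Sigma)$ be the closure of the set of attracting laminations of the pseudo-Anosov elements of $\Gamma$.

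\begin{theorem}\label{limitsets}
Suppose that $\Gamma\subset\Mod(\Sigma)$ contains a pseudo-Anosov map. Then there is a pseudo-Anosov $f\in\Gamma$ such that for every $M$ as above the following are equivalent:
\begin{enumerate}
\item a finite index subgroup of $\Gamma$ partially extends to $M$,
\item $\Lambda(\Gamma)\subset\Lambda(M)$,
\item $\Lambda(M)$ contains a nonempty open subset of $\Lambda(\Gamma)$,
\item $\lambda_+(f)\in\Lambda(M)$.
\end{enumerate}
\end{theorem}

The theorem of \cite{BJM} is the case of a cyclic group. Our last result shows that holomorphic families are as far from extending as possible.

\begin{theorem}\label{holomorphic}
Let $\Sigma$ be connected of genus at least $2$.
\begin{enumerate}
\item Let $q$ be any nonzero holomorphic quadratic differential on a Riemann surface marked by $\Sigma$. For almost every $\theta$, the vertical lamination of $e^{i\theta}q$ lies in none of the sets $\Lambda(M)$.
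\item Consider a non-isotrivial holomorphic family with fiber $\Sigma$ over a compact Riemann surface with finitely many points removed. Its monodromy group contains a pseudo-Anosov map no power of which extends to a filling of $\Sigma$, or to a nontrivial compression body with exterior boundary $\Sigma$.
\end{enumerate}
\end{theorem}

\subsection*{Remarks}
The extension problem for one map goes back to Bonahon's computation of the cobordism group of surface automorphisms \cite{Bonahon}, the work of Casson and Gordon on fibered ribbon knots \cite{CG}, and the algorithm of Casson and Long \cite{CL}. Ackermann \cite{Ackermann} and Maher--Schleimer \cite{MS} gave other proofs of the theorem of \cite{BJM}. Biringer--Lecuire \cite{BL} treated reducible maps, and Agol--Ren \cite{AR} enumerated the minimal compressions of an arbitrary homeomorphism. We know of no earlier theorem that passes from elements to groups in this setting. The difficulty is that the fillings of different elements need not be related to each other.

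The model for Corollary \ref{localglobal} is Ivanov's theorem \cite{Ivanov}: if each element of a group has a periodic curve, then a finite index subgroup fixes a curve. Theorem \ref{limitsets} gives the exact analogue for the compression body graph. Indeed, a pseudo-Anosov map with bounded orbits in that graph has its laminations in some $\Lambda(C)$, by \cite{MS}, so every subgroup with a bounded orbit has a finite orbit. Maher and Schleimer had found elements with unbounded orbits in the terms of the Johnson filtration.

Kerckhoff proved that $\Lambda(M)$ has measure zero \cite{Kerckhoff}; see also \cite{Gadre}. This follows from Theorem \ref{holomorphic}(1) by integrating over $q$. The passage to \emph{every} flat surface is in the spirit of the theorem of Kerckhoff, Masur and Smillie on unique ergodicity \cite{KMS}. Theorem \ref{holomorphic}(2) strengthens Shiga's theorem \cite{Shiga} that such monodromy groups are irreducible.

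\vspace{3mm}
Here is the plan of the proof. In Section \ref{genericsec} we call an element of $\Gamma$ generic if finitely many given quasimorphisms are nonzero on it. This notion behaves well under homomorphisms, so we can prove by induction on $\Sigma$ that a generic $f$ satisfies Theorem \ref{Main}.

Cut $\Sigma$ along the reducing curves of $\Gamma$, and suppose that a power of $f$ extends to $M$. If some piece is compressible, we find in $M$ a compression body from a finite list, each member of which is virtually $\Gamma$-invariant. We then pass to its interior boundary. The list comes from Section \ref{disksec}, where a compactness property of disk sets is combined with the Baire category theorem; this also proves Theorem \ref{limitsets}. If no piece is compressible, then the pieces on which $f$ is pseudo-Anosov bound an interval bundle in $M$. In Section \ref{mainsec} we change the marking so that all of $\Gamma$ preserves this bundle. The remaining obstruction is a homomorphism to an abelian group, and $f$ detects it as well.

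Theorem \ref{holomorphic} is proved in Section \ref{holosec}, using algebraic limits of Schottky groups.

\section{Preliminaries}\label{prelim}

We collect here the standard results used below.

\subsection{The curve graph}
Let $Y$ be a compact, connected, oriented surface that supports a pseudo-Anosov map. We allow the torus, where `pseudo-Anosov' means Anosov. Isotopies of $Y$ need not fix $\partial Y$. Let $G_Y\subset\Mod(Y)$ be the kernel of the action on $H_1(Y;\BZ/3)$ and $\pi_0(\partial Y)$. It is torsion-free and of finite index, and it is normalized by all homeomorphisms of $Y$.

The curve graph $\CC(Y)$, which is the Farey graph in the three smallest cases, is Gromov hyperbolic. Pseudo-Anosov maps $g$ act loxodromically, with repelling and attracting points $g^-,g^+\in\partial\CC(Y)$, and all other mapping classes have bounded orbits \cite{MM}. The boundary is completely metrizable \cite{BoS}. The action is cobounded and acylindrical \cite{Bowditch}, which has the following consequences; see \cite[Proposition 6]{BF}.

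\begin{fact}\label{wpd}
Let $g,h\in G_Y$ be pseudo-Anosov.
\begin{enumerate}
\item The stabilizer of $\{g^-,g^+\}$ in $G_Y$ is infinite cyclic. If $h$ fixes one of these points, it fixes both.
\item If $(g^-,g^+)$ lies in the closure of the $G_Y$-orbit of $(h^-,h^+)$, then $g$ and $h$ have positive powers that are conjugate in $G_Y$.
\end{enumerate}
\end{fact}

By (1), pseudo-Anosov elements of $G_Y$ have at most one $k$th root in $G_Y$, and no positive power of $g$ is conjugate in $G_Y$ to a negative power. Also, the centralizer of $g$ in the extended mapping class group contains $\langle g\rangle$ as a central subgroup of finite index, so it has only finitely many elements of finite order.

If $\Gamma\subset G_Y$ contains a pseudo-Anosov map, let $L(\Gamma)\subset\partial\CC(Y)$ be the closure of the set of fixed points of its pseudo-Anosov elements. This set does not change on passing to a finite index subgroup. Either $\Gamma$ is cyclic and $L(\Gamma)$ has two points, or the pairs $(g^-,g^+)$ with $g\in\Gamma$ are dense in $L(\Gamma)\times L(\Gamma)$.

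\subsection{Laminations}
When $\chi(Y)<0$ we fix a hyperbolic metric on $Y$ with geodesic boundary, and represent curves by geodesics. An \emph{ending lamination} is a minimal geodesic lamination $\xi$ that crosses every vertex of $\CC(Y)$. Every other minimal lamination in the interior of $Y$ crosses $\xi$. Klarreich \cite{Klarreich} identified $\partial\CC(Y)$ with the set of ending laminations: curves $a_n$ converge to $\xi$ if and only if all their accumulation points in $\PML(Y)$ are supported on $\xi$.

\subsection{Subgroups}\label{pure}
We use the following results of Ivanov \cite{Ivanov}. An infinite subgroup of $\Mod(Y)$ without pseudo-Anosov elements has a nonempty canonical reducing multicurve, which is preserved by its normalizer.

Moreover, after replacing $\Gamma\subset\Mod(\Sigma)$ by a finite index subgroup, there is a multicurve $\sigma$, possibly empty, with the following properties. Let $N(\sigma)$ be an annular neighborhood of $\sigma$, and call the closures of the components of $\Sigma\setminus N(\sigma)$ \emph{pieces}. Every element of $\Gamma$ has a representative that is the identity on $\partial N(\sigma)$ and preserves each piece. For each piece $Y$, the restriction $\rho_Y:\Gamma\to\Mod(Y)$ is either trivial, or has an image $\Gamma_Y\subset G_Y$ that contains a pseudo-Anosov map. In the second case we call $Y$ \emph{active}.

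\subsection{Compression bodies}
For a multicurve $\Delta\subset\Sigma$, let $\Sigma[\Delta]$ be the result of attaching $2$-handles to one side of $\Sigma\times[0,1]$ along $\Delta$ and capping off spheres. The other side is the exterior boundary $\partial_+\Sigma[\Delta]=\Sigma$, and the rest of the boundary is written $\partial_-\Sigma[\Delta]$. If $M$ is irreducible, $\Sigma\subset\partial M$ and the curves of $\Delta$ bound disks in $M$, then $\Sigma[\Delta]$ embeds in $M$ by a map that is the identity on $\Sigma$. A mapping class extends to $\Sigma[\Delta]$ if it preserves the normal closure of $\Delta$ in the fundamental group of each component \cite[Lemma 4.2]{BJM}.

\section{Examples}

The first example shows that one must pass to a finite index subgroup in Corollary \ref{localglobal}, even if no powers are needed in the hypothesis. The second shows that the conjugation in Theorem \ref{Main} is necessary.

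\begin{example}[Finite index]
The quaternion group $Q_8$ acts on the surface of genus $2$ with quotient a sphere with three cone points of order $4$. Each element lies in a cyclic subgroup of order $4$. The quotient by such a subgroup is a sphere with four cone points, whose monodromies are $1,-1,2,2\in\BZ/4$. This orbifold bounds a ball containing two trivial arcs of orders $4$ and $2$, and the corresponding branched cover is a handlebody. So every element of $Q_8$ extends to a handlebody.

If all of $Q_8$ extended to one handlebody, it would act isometrically on the Schottky uniformization of an invariant conformal structure. The equivariant loop theorem \cite{MY} would then give an invariant multicurve. This is impossible, since the quotient orbifold has no essential simple closed curves and no cone points of order $2$.
\end{example}

\begin{example}[Conjugation]
Let $M=S\times[0,1]$, where $S$ is closed of genus at least $2$, and let $\Gamma=E(M)$ be the diagonal copy of $\Mod(S)$. Given $f=(g,g)\in\Gamma$, choose $h\in\Mod(S)$ of infinite order that commutes with a power of $g$, and set $c=(1,h)$. Then a power of $f$ extends to $cM$. However, $\Gamma\cap E(cM)$ is the centralizer of $h$, which has infinite index.
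\end{example}

\section{Generic elements}\label{genericsec}

A \emph{homogeneous quasimorphism} on a group is a real function $q$ such that $q(ab)-q(a)-q(b)$ is bounded and $q(a^n)=nq(a)$ for all $n\in\BZ$. Such functions are conjugation invariant.

\begin{definition}
A subset $X$ of a group $\Gamma$ is \emph{negligible} if there are a finite index subgroup $\Gamma_0$ and nonzero homogeneous quasimorphisms $q_1,\dots,q_k$ on $\Gamma_0$, with $k\geq0$, such that each element of $X\cap\Gamma_0$ is a zero of some $q_i$. A property holds for \emph{generic} $f\in\Gamma$ if it holds outside a negligible set.
\end{definition}

A nonzero homogeneous quasimorphism remains nonzero on every finite index subgroup. So finite unions of negligible sets are negligible, and genericity can be checked in a finite index subgroup. The preimage of a negligible set under a surjective homomorphism is also negligible.

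\begin{lemma}\label{exists}
No group is a negligible subset of itself.
\end{lemma}

\begin{proof}
Suppose that $q_1,\dots,q_{j-1}$ are nonzero at $a\in\Gamma_0$, and choose $b\in\Gamma_0$ with $q_j(b)\neq0$. Then
$$q_i(a^{n^2}b^n)=n^2q_i(a)+nq_i(b)+O(1)$$
is nonzero for all $i\leq j$ when $n$ is large. Now induct, starting from $a=1$.
\end{proof}

Our quasimorphisms are the counting functions of Fujiwara \cite{Fujiwara} and Bestvina--Fujiwara \cite{BF}. We need their construction in the following form. Write $\partial^2\CC(Y)$ for the space of ordered pairs of distinct boundary points.

\begin{lemma}\label{counting}
Let $G\subset G_Y$ be a subgroup and let $g\in G$ be pseudo-Anosov. Let $Z\subset\partial^2\CC(Y)$ be closed, $G$-invariant and invariant under exchanging coordinates, with $(g^-,g^+)\notin Z$. Then there is a homogeneous quasimorphism $q$ on $G$ with $q(g)>0$, such that $q(h)=0$ whenever $h$ is not pseudo-Anosov or $(h^-,h^+)\in Z$.
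\end{lemma}

\begin{proof}
By Fact \ref{wpd}, the pair $(g^-,g^+)$ has a neighborhood $U$ that misses both $Z$ and the $G$-orbit of $(g^+,g^-)$.

Fix a vertex $o$, and let $w$ be a geodesic from $g^{-N}o$ to $g^No$. Since $(g^no)$ is a quasi-geodesic, there is some $K$, independent of $N$ and $n$, such that the concatenation of $n$ consecutive $g^{2N}$-translates of $w$ is at most $nK$ longer than the distance between its endpoints. Fix an integer $W>K$, and take $N$ large enough that $|w|\geq2W$. For an edge path $\alpha$, let $|\alpha|_w$ be the largest number of non-overlapping $G$-translates of $w$ in $\alpha$, and set
$$c_w(x,y)=d(x,y)-\min_\alpha\big(|\alpha|-W|\alpha|_w\big),$$
where $\alpha$ runs over paths from $x$ to $y$. This function is $2$-Lipschitz in each variable. By \cite[Section 3]{Fujiwara}, minimizing paths are $(2,4W)$-quasi-geodesics, and
$$h\longmapsto c_w(o,ho)-c_{w^{-1}}(o,ho)$$
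is a quasimorphism. Let $q$ be its homogenization. As $0\leq c_w\leq W|\alpha|_w$ for a minimizing path $\alpha$, the function $q$ vanishes on elements with bounded orbits.

Let $h$ be pseudo-Anosov. Apart from two end segments whose lengths are bounded independently of $n$, a minimizing path from $o$ to $h^no$ fellow travels a uniform quasi-geodesic from $h^-$ to $h^+$. The fellow traveling constant $R$ depends only on $W$ and $Y$. If $c_w(o,h^no)$ is unbounded, then some translate $\gamma w$ occurs away from the end segments. So a uniform quasi-geodesic from $\gamma^{-1}h^-$ to $\gamma^{-1}h^+$ passes within $R$ of $g^{-N}o$ and later of $g^No$. For $N$ large, independently of $h$, this forces $\gamma^{-1}(h^-,h^+)\in U$. In the same way, if $c_{w^{-1}}(o,h^no)$ is unbounded then a translate of $(h^+,h^-)$ lies in $U$.

It follows that $q(h)=0$ when $(h^-,h^+)\in Z$, and that $c_{w^{-1}}(o,g^no)$ is bounded. Since $c_w(o,g^{2Nn}o)\geq n(W-K)-O(1)$, we have $q(g)>0$.
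\end{proof}

Taking $Z=\emptyset$ shows that a generic element of $G$ is pseudo-Anosov. The next lemma says that a generic element also detects whether two actions on $Y$ are conjugate.

\begin{lemma}\label{matching}
Let $\rho_1,\rho_2:\Gamma\to G_Y$ be homomorphisms, and suppose that $\rho_1(\Gamma)$ contains a pseudo-Anosov map. Then either $\rho_1$ and $\rho_2$ are conjugate by an element of $G_Y$, or for generic $f\in\Gamma$ there is no $k\geq1$ such that $\rho_1(f^k)$ and $\rho_2(f^k)$ are conjugate in $G_Y$.
\end{lemma}

\begin{proof}
If $q\circ\rho_1\neq q\circ\rho_2$ for some homogeneous quasimorphism $q$ on $G_Y$, then the difference of these functions gives the second alternative. So assume that they agree for every $q$.

Let $\gamma\in\Gamma$, and write $g=\rho_1(\gamma)$ and $h=\rho_2(\gamma)$. By Lemma \ref{counting} with $Z=\emptyset$, if one of $g,h$ is pseudo-Anosov then so is the other. Suppose they both are, and let $Z$ be the closure of the $G_Y$-orbits of $(h^-,h^+)$ and $(h^+,h^-)$. The same lemma shows that $(g^-,g^+)\in Z$, so $g^a$ is conjugate to $h^b$ for some nonzero integers $a,b$. Evaluating a quasimorphism with $q(g)=q(h)\neq0$ gives $a=b$. By uniqueness of roots, $g$ and $h$ are conjugate in $G_Y$.

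The torsion-free group $\rho_2(\ker\rho_1)$ has no pseudo-Anosov elements, and is normalized by one. So it is trivial, by Section \ref{pure}. Thus $\rho_2=\phi\circ\rho_1$, where $\phi$ is a homomorphism from $H=\rho_1(\Gamma)$ to $G_Y$ that takes every pseudo-Anosov element to a conjugate. If $H$ is cyclic we are done.

Otherwise we apply a theorem of Antol\'in, Minasyan and Sisto \cite[Theorem 7.1]{AMS}. It concerns a group $G$ acting coboundedly and acylindrically on a hyperbolic space, a subgroup $H$ that contains a loxodromic element and is not virtually cyclic, and a homomorphism $\phi:H\to G$ such that $h$ and $\phi(h)$ have conjugate nonzero powers for every loxodromic $h\in H$. The conclusion is that $\phi(h)=u\,\varepsilon(h)h\,u^{-1}$ for some fixed $u\in G$, where $\varepsilon$ takes values in a finite subgroup of $G$. As $G_Y$ is torsion-free, our $\phi$ is a conjugation.
\end{proof}

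\section{Limits of disk sets}\label{disksec}

Throughout this section $Y\subset\Sigma$ is a connected essential subsurface, possibly a component, that has $\chi(Y)<0$ and supports a pseudo-Anosov map. A \emph{curve} is a vertex of $\CC(Y)$.

\begin{definition}
Let $M$ be a compact, orientable, irreducible $3$-manifold with $\Sigma\subset\partial M$, in which no component of $\partial Y$ bounds a disk. The set $D$ of curves that bound disks in $M$ is called a \emph{disk set} if it is nonempty. We write $\partial D$ for the set of its accumulation points in $\partial\CC(Y)$.
\end{definition}

The group $G_Y$ permutes the disk sets, since its elements are represented by homeomorphisms of $\Sigma$ supported in $Y$.

We will use the usual outermost disk surgery. If $\alpha\subset D$ is a multicurve and $b\in D$ crosses $\alpha$, then there is a \emph{wave}: a subarc $w\subset\alpha$ that meets $b$ exactly in its endpoints, dividing $b$ into arcs $b'$ and $b''$, such that $w\cup b'$ and $w\cup b''$ both bound disks. These two loops are essential because geodesics form no bigons, and they are not peripheral by our assumption on $\partial Y$. So they lie in $D$. Both have smaller intersection number with $\alpha$ than $b$ does.

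For sets of curves, write $D_n\to D$ if the indicator functions converge pointwise. Since there are countably many curves, every sequence has a convergent subsequence. The next lemma is a combinatorial counterpart of the compactness of generalized Bers slices in \cite{BJM}.

\begin{lemma}\label{compact}
Suppose that $D_n$ are disk sets and $D_n\to D\neq\emptyset$. Then $D$ is a disk set, and $D\subset D_n$ for large $n$. If $\Delta$ is any maximal multicurve in $D$, then $D$ is the disk set of $\Sigma[\Delta]$.
\end{lemma}

\begin{proof}
For large $n$ we have $\Delta\subset D_n$, so $\Sigma[\Delta]$ embeds in the manifold that defines $D_n$. Hence $\Sigma[\Delta]$ defines a disk set $D'$ with $D'\subset D_n$ for large $n$. In particular $D'\subset D$.

We show that every $b\in D$ lies in $D'$, by induction on $i(b,\Delta)$. If this is zero, then $b\in\Delta$. Otherwise, each $D_n$ with $n$ large provides a wave $w\subset\Delta$. There are finitely many possible arcs, so one of them occurs infinitely often. The curves $w\cup b'$ and $w\cup b''$ then lie in $D$, and so in $D'$ by induction. Therefore $b$ is null-homotopic in $\Sigma[\Delta]$, and bounds a disk there by Dehn's Lemma.
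\end{proof}

Applied to a constant sequence, the lemma says that a disk set $D$ is determined by any maximal multicurve $\Delta\subset D$. This has three consequences. There are only countably many disk sets. Chains of disk sets have bounded length, since the size of a largest multicurve increases strictly along a chain. Finally, a mapping class of $\Sigma$ that preserves $Y$ and $D$ extends to $\Sigma[\Delta]$.

When $Y$ is closed, the following proposition is essentially the stability theorem of Maher and Schleimer \cite{MS}, which they prove with train tracks. We need it for subsurfaces, and give a direct proof based on the short wave argument of Casson and Long \cite{CL}.

\begin{prop}\label{limits}
Suppose that $D_n$ are disk sets with $D_n\to D$, and that $a_n,b_n\in D_n$ converge to distinct points $\xi,\eta\in\partial\CC(Y)$. Then $D$ is nonempty and $\xi,\eta\in\partial D$.
\end{prop}

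\begin{proof}
Pass to a subsequence so that $a_n$ has a Hausdorff limit $\hat\xi$. This is a lamination in the interior of $Y$ that contains $\xi$, so every leaf of $\hat\xi$ accumulates on all of $\xi$. We use the following observation twice.

\begin{itemize}
\item[$(*)$] If curves $m_n$ have a Hausdorff limit $\mu$ that crosses $\xi$, then there is some $R$ such that for large $n$ every subarc of $a_n$ of length $R$ crosses $m_n$.
\end{itemize}
For otherwise, a limit of longer and longer subarcs would be a leaf of $\hat\xi$ that does not cross $\mu$, although it accumulates on $\xi$.

Let $m_n$ be a shortest curve in $D_n$, and pass to a subsequence with Hausdorff limit $\mu$. Since $\xi$ and $\eta$ cross, $\mu$ does not contain both. By symmetry we may assume that it does not contain $\xi$, and therefore crosses $\xi$. By $(*)$, there is a wave of length at most $R$ in $a_n$ with endpoints on $m_n$. One of the two resulting curves of $D_n$ has length at most $\ell(m_n)/2+R$. So $\ell(m_n)\leq2R$. Some curve thus lies in infinitely many $D_n$, and $D\neq\emptyset$.

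Now give $\xi$ a transverse measure, and let $m\in D$. Apply $(*)$ to the constant sequence $m$. For large $n$ we obtain waves $w_n\subset a_n$ of bounded length, which surger $m$ into two curves of $D_n$ of bounded length. Along a subsequence these two curves are constant up to isotopy, so they define $m',m''\in D$ with
$$i(m',\xi)+i(m'',\xi)\leq i(m,\xi)+2\,\xi(w_n).$$
Here $\xi(w_n)$ is the transverse measure of $w_n$. It tends to zero, because the arcs $w_n$ accumulate only on compact arcs in leaves of $\hat\xi$, and the measure has no atoms. Hence one of $m',m''$ meets $\xi$ at most half as much as $m$ does.

Repeating, we find curves $c_k\in D$ with $i(c_k,\xi)\to0$. All their projective limits are supported on $\xi$, so $\xi\in\partial D$. The same argument applies to $\eta$.
\end{proof}

For $P\subset\partial\CC(Y)$, let $\CF(P)$ be the set of minimal elements among the disk sets $D$ with $P\subset\partial D$. Every such $D$ contains a member of $\CF(P)$.

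\begin{corollary}\label{stability}\
\begin{enumerate}
\item Distinct points $\xi,\eta\in\partial\CC(Y)$ have open neighborhoods $U,V$ in $\CC(Y)\cup\partial\CC(Y)$ such that every disk set $D$ meeting both $U$ and $V$ has $\xi,\eta\in\partial D$.
\item If $P$ has at least two points, then $\CF(P)$ is finite.
\item If $g\in G_Y$ is pseudo-Anosov and $D$ is a disk set with $g^+\in\partial D$, then $g^-\in\partial D$.
\end{enumerate}
\end{corollary}

\begin{proof}
If (1) fails, take counterexamples $D_n$ for a shrinking sequence of neighborhoods, and pass to a limit $D$. Then $\xi,\eta\in\partial D$ and $D\subset D_n$ for large $n$, a contradiction.

If (2) fails, take a convergent sequence $D_n\to D$ of distinct members of $\CF(P)$. Proposition \ref{limits} applies to every pair of points in $P$, so $P\subset\partial D$. Since $D\subset D_n$ for large $n$, minimality gives $D_n=D$, again a contradiction.

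For (3), choose $m\in D$. The disk set $g^{-n}D$ accumulates at $g^+$ and contains the curve $g^{-n}m$, which tends to $g^-$. By (1), we have $g^-\in\partial(g^{-n}D)$ for large $n$, and so $g^-\in\partial D$.
\end{proof}

We can now pass from elements to groups.

\begin{prop}\label{groups}
Suppose that $\Gamma\subset G_Y$ contains a pseudo-Anosov map, and let $L=L(\Gamma)$.
\begin{enumerate}
\item If $D$ is a disk set and $\partial D$ contains a nonempty open subset of $L$, then $L\subset\partial D$.
\item A generic $f\in\Gamma$ is pseudo-Anosov, and has the property that every disk set $D$ with $f^+\in\partial D$ satisfies $L\subset\partial D$.
\end{enumerate}
\end{prop}

\begin{proof}
If $\Gamma$ is cyclic, both statements follow from Corollary \ref{stability}(3). So assume that the pairs $(g^-,g^+)$ are dense in $L\times L$. As $g^+$ ranges over a nonempty open subset of $L$, the points $g^-$ are dense in $L$. So (1) also follows from Corollary \ref{stability}(3).

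By (1), for each of the countably many disk sets with $L\not\subset\partial D$, the closed set $L\cap\partial D$ is nowhere dense in $L$. By Baire's theorem there is a point $\xi\in L$ that lies in none of these sets. Choose $\eta\in L\setminus\{\xi\}$, and take $U,V$ from Corollary \ref{stability}(1). Any disk set that meets both $U$ and $V$ accumulates at $\xi$, and therefore on all of $L$.

Let $O$ be the union of the $\Gamma$-translates of $U\times V$ and $V\times U$. As $L$ is $\Gamma$-invariant, any disk set that accumulates at both points of a pair in $O$ accumulates on all of $L$. The set $Z=\partial^2\CC(Y)\setminus O$ is closed, symmetric and $\Gamma$-invariant, and by density it omits $(g^-,g^+)$ for some $g\in\Gamma$. By Lemma \ref{counting}, a generic $f$ is pseudo-Anosov with $(f^-,f^+)\in O$. If $f^+\in\partial D$ then also $f^-\in\partial D$, and (2) follows.
\end{proof}

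\begin{proof}[Proof of Theorem \ref{limitsets}]
We may assume that $\Gamma\subset G_\Sigma$. Take $Y=\Sigma$, and let $f$ be as in Proposition \ref{groups}(2). Iterating meridians shows that (1) implies (2), and (2) clearly implies (3) and (4).

Let $D$ be the disk set of $M$. By Klarreich's theorem, $\lambda_+(h)\in\Lambda(M)$ implies $h^+\in\partial D$. So (4) gives $L(\Gamma)\subset\partial D$. If (3) holds, choose $g\in\Gamma$ with $\lambda_+(g)$ in the given open set. As $\lambda_+(g)$ is uniquely ergodic, $\lambda_+(h)$ lies in this open set whenever $h\in\Gamma$ and $h^+$ is close to $g^+$. Thus $\partial D$ contains a neighborhood of $g^+$ in $L(\Gamma)$, and again $L(\Gamma)\subset\partial D$.

In either case, $D$ contains a member $D'$ of the finite $\Gamma$-invariant set $\CF(L(\Gamma))$. The stabilizer of $D'$ has finite index in $\Gamma$. It extends to $\Sigma[\Delta]\subset M$, where $\Delta$ is a maximal multicurve in $D'$.
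\end{proof}

\section{Interval bundles and the proof of Theorem \ref{Main}}\label{mainsec}

We first record how extensions behave under compression.

\begin{lemma}\label{compress}
Let $C=\Sigma[\Delta]$ and $\Sigma'=\partial_-C$. Let $G_C\subset\Mod(\Sigma)$ be the group of classes that extend to homeomorphisms of $C$ preserving each component of $\Sigma'$. Then restriction defines a surjective homomorphism $r:G_C\to\Mod(\Sigma')$. If $M=C\cup_{\Sigma'}M'$ is an irreducible filling of $\Sigma$, then $M'$ is irreducible and
$$G_C\cap E(M)=r^{-1}\big(E(M')\big).$$
\end{lemma}

\begin{proof}
A homeomorphism of $C$ that is the identity on $\Sigma$ acts trivially on the fundamental group of each component. The components of $\Sigma'$ carry pairwise non-conjugate free factors, each of which is its own normalizer. So the homeomorphism is isotopic to the identity on $\Sigma'$, and $r$ is well defined. It is surjective because $C$ is obtained from a collar of $\Sigma'$ by adding $0$-handles and $1$-handles, and a homeomorphism of $\Sigma'$ can be isotoped to fix the attaching disks.

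The manifold $M'$ is irreducible since, up to balls, it is obtained by cutting $M$ along disks. Clearly $r^{-1}(E(M'))\subset E(M)$. Conversely, suppose that a homeomorphism of $\Sigma$ has extensions $F$ to $M$ and $\phi$ to $C$. Let $B\subset C$ be a system of disks bounded by $\Delta$. The systems $F(B)$ and $\phi(B)$ have the same boundary, so they are isotopic rel $\Sigma$ by irreducibility. Now $F(C)$ and $\phi(C)=C$ are regular neighborhoods of $\Sigma\cup F(B)$ and $\Sigma\cup\phi(B)$ with their spheres filled in. Hence $F$ can be isotoped to preserve $C$, and it then restricts to $M'$.
\end{proof}

For the next two lemmas, fix $\Gamma$ and $\sigma$ as in Section \ref{pure}, and let $A$ be the union of the active pieces. A \emph{pairing} is a free, orientation reversing involution of $A$ that preserves no torus component. An interval bundle $W\subset M$ \emph{realizes} a pairing $\tau$ if $W\cap\partial M=A$ is its horizontal boundary, and $\tau$ exchanges the endpoints of each fiber.

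The following lemma is a standard application of characteristic submanifold theory; compare \cite{Bonahon} and \cite{BL}.

\begin{lemma}\label{window}
Let $M$ be an irreducible filling in which every piece is $\pi_1$-injective. Suppose that $f\in\Gamma\cap E(M)$ is pseudo-Anosov on every active piece. Then some interval bundle in $M$ realizes a pairing that commutes up to isotopy with a power of $f|_A$.
\end{lemma}

\begin{proof}
Discard the components of $M$ that miss $A$. These include all solid tori, since an Anosov map preserves no slope.

The pieces and the annuli of $N(\sigma)$ are the faces of a complete boundary pattern on $M$, in the sense of Johannson \cite{Johannson}. We check that it is useful, meaning that the boundary of every disk with at most three faces is trivial in the pattern. Three faces cannot occur, as pieces and annuli alternate. If the boundary of the disk can be pushed into a piece, it is trivial there by hypothesis. The remaining case is a disk $B$ whose boundary crosses $\sigma$ exactly once, in a component $s$. The boundary of a regular neighborhood of $\partial B\cup s$ then bounds a disk in $M$ and misses $\sigma$, so it is trivial in $\Sigma$. This makes the component of $M$ containing $B$ a solid torus, which was excluded.

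Let $V$ be the characteristic submanifold of this pattern. Its components are interval bundles and Seifert fibered spaces, admissibly fibered and with essential frontier. Every essential annulus or torus can be admissibly isotoped into $V$, and the twists along such surfaces generate a finite index subgroup of the mapping class group of the pattern \cite[Section 10 and Corollary 27.6]{Johannson}. So a power $f^k$ has an extension $F$ that is a product of twists along annuli and tori in $V$.

Let $Y$ be active. Then $f^k|_Y$ is a product of Dehn twists about curves in $V\cap Y$. As it is pseudo-Anosov, these curves fill $Y$. Hence some component of $V\cap Y$ is isotopic to $Y$. Let $V_0$ be the component of $V$ containing it.

If $\chi(Y)<0$, then $V_0$ is an interval bundle and our subsurface is a horizontal boundary component. If $V_0$ has a second horizontal boundary component, then that component is an essential subsurface of a face, and $F$ is pseudo-Anosov on it. It is therefore isotopic to another active piece.

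If $Y$ is a torus, then $V_0$ is $T^2\times[0,1]$, since any other Seifert fibered space determines a finite set of slopes on each boundary torus. The map $F$ is Anosov on the other boundary torus of $V_0$. Since $F$ preserves faces and fixes the frontier of $V$, that torus is a single face, and so an active piece.

Shrink the bases of all these bundles slightly, and isotope their union so that it meets $\partial M$ in $A$. It then realizes a pairing $\tau$. Since $F$ preserves each $V_0$ and each of its horizontal boundary components, $f^k|_A$ commutes with $\tau$ on fundamental groups up to inner automorphisms. So they commute up to isotopy.
\end{proof}

We will need to straighten homeomorphisms with respect to pairings.

\begin{fact}\label{straighten}
If $\tau,\tau'$ are pairings and $h$ is a homeomorphism of $A$ with $h\tau h^{-1}$ isotopic to $\tau'$, then $h$ is isotopic to a homeomorphism that conjugates $\tau$ to $\tau'$.
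\end{fact}

On two components that $\tau$ exchanges, simply redefine $h$ on one of them. If $\tau$ preserves $Y$, then $\pi_1(Y/\tau)$ is the preimage in $\Aut(\pi_1Y)$ of $\langle\tau_*\rangle\subset\Out(\pi_1Y)$. So $h_*$ extends to an isomorphism between the fundamental groups of the two quotient surfaces, and this isomorphism respects boundary subgroups. It is induced by a homeomorphism, one of whose lifts is isotopic to $h|_Y$.

\begin{lemma}\label{pairings}
There is a finite set $\CP$ of pairings, each commuting up to isotopy with every element of $\Gamma|_A$, such that a generic $f\in\Gamma$ has the following property. If a pairing $\tau$ commutes up to isotopy with a power of $f|_A$, then $c\tau c^{-1}\in\CP$ for some homeomorphism $c$ of $\Sigma$ that preserves each piece and commutes with $f$ in $\Mod(\Sigma)$.
\end{lemma}

\begin{proof}
Let $Y,Y'$ be active pieces, possibly equal. The isotopy classes of orientation reversing homeomorphisms $Y\to Y'$ form finitely many cosets $hG_Y$. For each coset, apply Lemma \ref{matching} to $\rho_Y$ and $h^{-1}\rho_{Y'}h$. If these are conjugate in $G_Y$, fix a representative $h$ of the coset for which they are equal, and call it a \emph{matching}. We require $f$ to satisfy the second alternative of Lemma \ref{matching} for all the other cosets, and to be pseudo-Anosov on every active piece.

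Consider the pairings that are given, up to isotopy, by a matching and its inverse on each pair of exchanged pieces, and that commute up to isotopy with $\Gamma_Y$ on each preserved piece $Y$. They form finitely many isotopy classes, by the remarks after Fact \ref{wpd}. Let $\CP$ contain one representative of each.

Suppose now that $\tau$ commutes with $f^k|_A$ up to isotopy, and that $\tau(Y)=Y'$. By the choice of $f$, the coset of $\tau|_Y$ contains a matching $h$. Write $\tau|_Y=hu$ with $u\in G_Y$. Then $u$ commutes with $\rho_Y(f^k)$. So $u$ and $\rho_Y(f)$ both lie in the infinite cyclic group $\langle v\rangle\subset G_Y$ that stabilizes the fixed points of $\rho_Y(f)$.

If $Y'\neq Y$, represent $v$ by a homeomorphism $\hat v$ of $\Sigma$ supported in $Y$, and let $c_Y\in\langle\hat v\rangle$ represent $u$. Up to isotopy, $f$ is the product of an element of $\langle\hat v\rangle$ and a homeomorphism supported outside $Y$, so $c_Y$ commutes with $f$. Conjugating $\tau$ by $c_Y$ changes $\tau|_Y$ to $h$.

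If $Y'=Y$, no change is needed. Indeed, $h$ commutes with $\rho_Y(f)$, and so with $v$ by uniqueness of roots. Thus $1=(hu)^2=h^2u^2$, and $u^2$ commutes with $\Gamma_Y$. Either $u=1$, or $u^2$ is pseudo-Anosov and $\Gamma_Y\subset\langle v\rangle$. In both cases $hu$ commutes with $\Gamma_Y$.

Let $c$ be the product of the maps $c_Y$, one for each exchanged pair. Then $c\tau c^{-1}$ is isotopic to a member of $\CP$. By Fact \ref{straighten}, we can isotope $c$ to make them equal.
\end{proof}

We are ready to prove the main theorem. By Lemma \ref{exists}, it is enough to prove the following statement, which is suited to induction.

\begin{restated}
Let $\Gamma\subset\Mod(\Sigma)$. For generic $f\in\Gamma$, if $M$ is any filling to which a power of $f$ extends, then a finite index subgroup of $\Gamma$ is conjugate into $E(M)$.
\end{restated}

\begin{proof}
It suffices to consider irreducible fillings. Indeed, let $M_0$ be the disjoint union of the irreducible prime summands of $M$. After composition with slides, which are the identity on $\partial M$, any homeomorphism of $M$ preserves the union of the punctured irreducible summands; see \cite[Appendix A]{Bonahon} and \cite{McC1}. So $E(M)\subset E(M_0)$. The reverse inclusion follows by isotoping a homeomorphism of $M_0$ to fix the balls used in the connected sum.

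We induct on the sum of the squares of the genera of the components of $\Sigma$. The empty surface is a trivial case, and the sum decreases on passing from $\Sigma$ to $\partial_-\Sigma[\Delta]$ when $\Delta\neq\emptyset$. We may pass to finite index subgroups freely, so let $\sigma$ and $A$ be as above. Before choosing $f$, we make two finite lists.

\vspace{2mm}\noindent\emph{The list of multicurves.} It consists of
\begin{itemize}
\item each component of $\sigma$;
\item for each inactive piece $Y$, one essential non-peripheral curve in $Y$ from each orbit under the homeomorphisms of $\Sigma$ supported in $Y$;
\item for each active piece $Y$ with $\chi(Y)<0$, a maximal multicurve in each member of $\CF(L(\Gamma_Y))$.
\end{itemize}
The curves of the first two kinds are fixed by $\Gamma$, and the sets $\CF(L(\Gamma_Y))$ are finite and $\Gamma$-invariant. So after passing to a finite index subgroup, we have $\Gamma\subset G_C$ whenever $C=\Sigma[\Delta]$ with $\Delta$ on the list.

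\vspace{2mm}\noindent\emph{The list of abelian quotients.} Let $T\subset\Mod(\Sigma)$ be generated by the Dehn twists about the components of $\sigma$. For $\tau\in\CP$, let $K_\tau\subset\Mod(\Sigma)$ be the group of classes of homeomorphisms that are supported in $A$, preserve its components, and commute with $\tau$. The groups $K_\tau$ and $T$ commute with each other.

We claim that $\Gamma\subset K_\tau T$. If $\gamma\in\Gamma$, then by Fact \ref{straighten} we can isotope $\gamma|_A$ to commute with $\tau$. A free orientation reversing involution preserves no boundary circle, so a further equivariant isotopy makes this map the identity on $\partial A$. This gives an element of $K_\tau$ that agrees with $\gamma$ on every piece, and so differs from $\gamma$ by an element of $T$.

For a filling $M$, set $T_M=T\cap E(M)$. By a theorem of McCullough \cite[Theorem 2]{McC2}, a multitwist that extends to $M$ is the boundary value of a product of twists along disks and annuli whose boundary curves are isotopic to its twisting curves. So $T_M$ is generated by elements that are products of at most two twists about components of $\sigma$, or their inverses. In particular, only finitely many subgroups $T_M$ occur as $M$ varies. We thus have a finite list of homomorphisms
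$$\Gamma\longrightarrow K_\tau T/K_\tau T_M,\qquad \tau\in\CP,$$
to finitely generated abelian groups.

\vspace{2mm}\noindent\emph{The choice of $f$.} Each of the following conditions holds for generic $f\in\Gamma$, and so they hold simultaneously.
\begin{itemize}
\item[(a)] For each listed $\Delta$, with $r$ as in Lemma \ref{compress}, the element $r(f)$ satisfies the theorem for the group $r(\Gamma)$. This is generic by induction.
\item[(b)] For each active piece $Y$, the map $\rho_Y(f)$ is pseudo-Anosov. If $\chi(Y)<0$, it satisfies Proposition \ref{groups}(2) for $\Gamma_Y$.
\item[(c)] The element $f$ satisfies Lemma \ref{pairings}.
\item[(d)] If a listed homomorphism has infinite image, then it sends $f$ to an element of infinite order. This is generic because the image has a nonzero homomorphism to $\BZ$.
\end{itemize}
Fix such an $f$, and let $M$ be an irreducible filling with $f^k\in E(M)$.

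\vspace{2mm}\noindent\emph{Case 1: some piece $Y$ is not $\pi_1$-injective in $M$.} We first arrange that some listed multicurve $\Delta$ bounds disks in $M$. This is already true if a component of $\sigma$ bounds a disk, so suppose that none does. The Loop Theorem gives a non-peripheral meridian in $Y$.

If $Y$ is inactive, some homeomorphism $c$ supported in $Y$ takes this meridian to a listed curve. As $c$ commutes with $\Gamma$, we may replace $M$ by $cM$. If $Y$ is active, it is not a torus, since a compressible torus has a unique meridian. So $M$ defines a disk set $D$ in $Y$. It is invariant under $f^k$, so $\rho_Y(f)^+\in\partial D$. By (b) we have $L(\Gamma_Y)\subset\partial D$. Hence $D$ contains a member of $\CF(L(\Gamma_Y))$, and therefore a listed multicurve.

Write $M=C\cup M'$ with $C=\Sigma[\Delta]$. By Lemma \ref{compress}, $r(f)^k\in E(M')$. By (a) and the surjectivity of $r$, there are a finite index subgroup $\Gamma_1\subset\Gamma$ and an element $c\in G_C$ with $r(c\Gamma_1c^{-1})\subset E(M')$. Applying Lemma \ref{compress} again gives $c\Gamma_1c^{-1}\subset E(M)$.

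\vspace{2mm}\noindent\emph{Case 2: every piece is $\pi_1$-injective in $M$.} By Lemma \ref{window} and (c), after replacing $M$ by some $cM$ with $c$ commuting with $f$, an interval bundle $W\subset M$ realizes a pairing $\tau\in\CP$. We still have $f^k\in E(M)$.

Every element of $K_\tau$ extends fiberwise over $W$ and by the identity over the rest of $M$. Therefore
$$K_\tau T\cap E(M)=K_\tau T_M,$$
so $\Gamma\cap E(M)$ is the kernel of a listed homomorphism. This kernel contains $f^k$. By (d), it has finite index in $\Gamma$.
\end{proof}

\section{Holomorphic disks and the proof of Theorem \ref{holomorphic}}\label{holosec}

In this section $\Sigma$ is connected of genus at least $2$. Let $M$ be a filling that is a handlebody or a twisted interval bundle. By Ahlfors--Bers theory \cite{MT}, each point $X$ of the Teichm\"uller space $\CT(\Sigma)$ is the conformal boundary of a convex cocompact structure on $M$. Write $s(X)$ for its holonomy $\pi_1M\to\PSL_2\BC$, up to conjugacy. The map $s$ is holomorphic and has discrete fibers, and $s(gX)=s(X)\circ g_*^{-1}$ for $g\in E(M)$.

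We parametrize the radii of the unit disk $\BD$ by hyperbolic arc length. The idea of taking radial limits of Kleinian groups along a holomorphic disk is due to Imayoshi and Shiga \cite{IS}, who used it in the Bers slice.

\begin{lemma}\label{fatou}
Let $\varphi:\BD\to\CT(\Sigma)$ be holomorphic. Along almost every radius, $s\circ\varphi$ converges to a discrete, faithful representation without parabolics.
\end{lemma}

\begin{proof}
For each nontrivial $x\in\pi_1M$, the function $z\mapsto\tr^2s(\varphi(z))(x)$ omits $[0,4]$. So it equals $\kappa+2+\kappa^{-1}$ for a holomorphic function $\kappa:\BD\to\BD\setminus\{0\}$. By the theorems of Fatou and of F.~and M.~Riesz, along almost every radius $\kappa$ has a limit that is neither $0$ nor $1$. Thus along almost every radius, all these countably many squared traces have finite limits different from $4$.

The representations along such a radius are precompact up to conjugacy \cite[Lemma 2.9]{BJM}. Their accumulation points are discrete and faithful by Chuckrow's theorem \cite{MT}. They have the same squared traces, so they are all conjugate, and they have no parabolics.
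\end{proof}

The next proposition says that a path with such a limit cannot keep moving through the thick part while carrying short meridians.

\begin{prop}\label{stall}
Let $M$ be a handlebody, and let $X_t$ be a path in $\CT(\Sigma)$ such that $s(X_t)$ converges as $t\to\infty$ to a discrete, faithful representation $\rho$ without parabolics. Suppose that there are $t_n\to\infty$ and $g_n\in\Mod(\Sigma)$ such that
\begin{enumerate}
\item $g_n^{-1}X_{t_n+u}\to Z_u$ for every $u\in\BR$, where $Z_u$ is a continuous path,
\item for some fixed curve $m$, each $g_n(m)$ is a meridian of $M$.
\end{enumerate}
Then $Z_u$ is constant.
\end{prop}

\begin{proof}
Choose representatives $\rho_n$ of $s(X_{t_n})$ that converge to $\rho$, and fix $o\in\BH^3$. As $\rho$ has no parabolics, its image is also the geometric limit of the images of the $\rho_n$. This is the theorem of Anderson and Canary \cite{AC} combined with tameness; see the introduction of \cite{BiS}. We use it in the following way. If $x_n\in\pi_1M$ and $\rho_n(x_n)$ moves $o$ a bounded distance, then $(x_n)$ has a constant subsequence. For along a subsequence $\rho_n(x_n)$ converges to some $\rho(x)$, so that $\rho_n(x_nx^{-1})\to1$, and then $x_n=x$ for large $n$ by J{\o}rgensen's inequality.

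Let $H_n\subset\BH^3$ be the convex hull of the limit set of $\rho_n$, and let $H_n'$ be its closed $1$-neighborhood. The quotient of $H_n'$ is a copy of $M$. The surfaces $g_n^{-1}X_{t_n}$ converge to $Z_0$. So the comparison between the conformal boundary and the convex core in \cite[Corollary 2.8]{BJM} gives uniformly Lipschitz homeomorphisms
$$p_n:Z_0\longrightarrow\partial H_n'/\rho_n(\pi_1M)$$
in the homotopy classes of the maps $g_n:\Sigma\to\partial M$.

We claim that $\partial H_n'$ comes within a bounded distance of $o$. The point $o_n\in H_n$ nearest to $o$ is at a bounded distance from $o$, since the axes of a fixed element converge. Using the orbit of $o_n$, map a fixed Cayley graph of $\pi_1M$ equivariantly into $H_n$, with geodesic edges of bounded length. By (2), the curve $p_n(m)$ lifts to a closed curve of bounded length on $\partial H_n'$. This lift bounds an embedded disk that cuts $H_n'$ into two unbounded parts. A path in the graph between far away points of the two parts crosses this disk algebraically once, so it meets every singular disk in $H_n'$ with the same boundary once its endpoints are far enough out. Coning gives such a singular disk of bounded diameter. Hence the lift of $p_n(m)$ lies a bounded distance from the orbit of $o_n$, and the claim follows by equivariance.

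We can therefore lift $p_n$ to a uniformly Lipschitz map $\BH^2\to\BH^3$ that sends a fixed base point a bounded distance from $o$. This lift is equivariant with respect to $\rho_n\circ h_n$, where $h_n:\pi_1\Sigma\to\pi_1M$ is induced by $g_n$ followed by the inclusion. For each generator $a$ of $\pi_1\Sigma$, the isometry $\rho_n(h_n(a))$ moves $o$ a bounded distance. After passing to a subsequence, $h_n$ is independent of $n$.

It follows that $g_ng_1^{-1}$ preserves the homomorphism $\pi_1\Sigma\to\pi_1M$ up to conjugacy. So it extends to a homeomorphism of $M$ that induces an inner automorphism, and it leaves $s$ invariant. For every $u$,
$$s(g_1Z_u)=\lim_n s(g_1g_n^{-1}X_{t_n+u})=\lim_n s(X_{t_n+u})=\rho.$$
As $s$ has discrete fibers, $Z_u$ is constant.
\end{proof}

Every disk set on $\Sigma$ is contained in that of a handlebody, as one sees by extending a maximal multicurve to a pants decomposition. There are only countably many such handlebodies up to equivalence.

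\begin{proof}[Proof of Theorem \ref{holomorphic}(1)]
It suffices to treat one handlebody $M$, with disk set $D$. Normalize $q$ to have unit area. The Teichm\"uller rays of the differentials $e^{i\theta}q$ are the radii of a holomorphic disk in $\CT(\Sigma)$. Let $q_t$ be the orbit of $e^{i\theta}q$ under the Teichm\"uller flow, and let $X_t$ be the underlying surface. The vertical and horizontal measured laminations of $q_t$ have the form $e^t\lambda_+$ and $e^{-t}\lambda_-$.

For almost every $\theta$, the conclusion of Lemma \ref{fatou} holds for $X_t$. By Athreya's large deviation estimate \cite[Theorem 1.1]{Athreya} and the Borel--Cantelli lemma, for almost every $\theta$ the orbit $q_t$ also spends a positive proportion of its time in a compact subset of the moduli space of quadratic differentials. Fix a $\theta$ with both properties, and suppose that $\lambda_+\in\Lambda(M)$.

A weak limit of the time averages along $q_t$ is a nonzero finite invariant measure, supported on the set of accumulation points of the orbit. By Poincar\'e recurrence, some accumulation point is recurrent in both time directions. So there are $t_n\to\infty$ and $g_n\in\Mod(\Sigma)$ with $g_n^{-1}q_{t_n}\to q'$, where $q'$ is recurrent in both directions in moduli space. Each of the two laminations $\lambda'_\pm$ of $q'$ meets every curve, since a curve missing one of them would have flat length tending to zero in one time direction. Their supports are thus distinct ending laminations $\xi$ and $\eta$.

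The laminations $g_n^{-1}\lambda_+$ converge projectively to $\lambda'_+$, and each is a projective limit of curves in $g_n^{-1}D$. So there are $a_n\in g_n^{-1}D$ with $a_n\to\xi$. Now fix $b\in D$ and set $b_n=g_n^{-1}b$. Then
$$g_n^{-1}(e^{-t_n}\lambda_-)\to\lambda'_-\qquad\text{and}\qquad i\big(b_n,g_n^{-1}(e^{-t_n}\lambda_-)\big)=e^{-t_n}i(b,\lambda_-)\to0,$$
so $b_n\to\eta$. By Proposition \ref{limits}, after passing to a subsequence some curve $m$ lies in every $g_n^{-1}D$. Proposition \ref{stall} now says that the Teichm\"uller geodesic of $q'$ is constant, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holomorphic}(2)]
Let $\Gamma$ be the monodromy group. The family gives a non-constant equivariant holomorphic map $\varphi$ from the universal cover of the base to $\CT(\Sigma)$. Since $\CT(\Sigma)$ is a bounded domain, this cover is $\BD$ and the base has finite hyperbolic area.

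Let $\Gamma_0\subset\Gamma$ have finite index. By ergodicity of the geodesic flow, almost every radius of $\BD$ is dense in the unit tangent bundle of the corresponding cover of the base. If $X_t$ is the image of such a radius under $\varphi$, there are $t_n\to\infty$ and $g_n\in\Gamma_0$ such that $g_n^{-1}X_{t_n+u}\to Z_u$ for all $u$, where $Z_u$ is the image of a geodesic. This path is not constant, because $\varphi$ is not.

If $\Gamma_0$ extended to a nontrivial compression body, it would preserve a set of meridians of some handlebody. This contradicts Lemma \ref{fatou} and Proposition \ref{stall}. So no finite index subgroup of $\Gamma$ extends to a nontrivial compression body. In particular, $\Gamma$ has no finite orbit of curves, and by Section \ref{pure} it contains a pseudo-Anosov map.

The element $f$ in Theorem \ref{limitsets} was generic, so we can choose a pseudo-Anosov $f\in\Gamma$ that satisfies both that theorem and Theorem \ref{Main}. By the former, no power of $f$ extends to a nontrivial compression body.

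Suppose that a power of $f$ extends to a filling. Then some finite index subgroup $\Gamma_0\subset\Gamma\cap G_\Sigma$ extends to a filling $M$, which we may take to be connected and irreducible. The boundary of $M$ is incompressible, since otherwise $\Gamma_0$ would preserve its disk set. By Lemma \ref{window}, $M$ is a twisted interval bundle.

Apply Lemma \ref{fatou} to $M$, and choose a radius as above along which $s(X_t)$ converges. For any curve $c\subset\Sigma$, the length of $g_n^{-1}(c)$ in $s(g_n^{-1}X_{t_n})$ equals the length of $c$ in $s(X_{t_n})$, and so is bounded. The representations $s(g_n^{-1}X_{t_n})$ converge to $s(Z_0)$, whose restriction to $\pi_1\Sigma$ is quasi-Fuchsian. Hence the curves $g_n^{-1}(c)$ have bounded length on $Z_0$. Taking a filling set of curves $c$, we see that $g_n$ equals a fixed $g$ along a subsequence. But then $s(gZ_u)=\lim_n s(X_{t_n+u})$ is independent of $u$. So $Z_u$ is constant, a contradiction.
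\end{proof}

\begin{thebibliography}{99}

\bibitem{Ackermann} R.~Ackermann, \emph{An alternative approach to extending pseudo-Anosovs over compression bodies}, Algebr. Geom. Topol. \textbf{15} (2015); arXiv:1303.3534.

\bibitem{AR} I.~Agol and Q.~Ren, \emph{Ribbon concordance of fibered knots and compressions of surface homeomorphisms}, arXiv:2603.10884.

\bibitem{AC} J.~Anderson and R.~Canary, \emph{Cores of hyperbolic $3$-manifolds and limits of Kleinian groups II}, J. London Math. Soc. \textbf{61} (2000).

\bibitem{AMS} Y.~Antol\'in, A.~Minasyan and A.~Sisto, \emph{Commensurating endomorphisms of acylindrically hyperbolic groups and applications}, Groups Geom. Dyn. \textbf{10} (2016); arXiv:1310.8605.

\bibitem{Athreya} J.~Athreya, \emph{Quantitative recurrence and large deviations for Teichm\"uller geodesic flow}, Geom. Dedicata \textbf{119} (2006).

\bibitem{BF} M.~Bestvina and K.~Fujiwara, \emph{Bounded cohomology of subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002).

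\bibitem{BJM} I.~Biringer, J.~Johnson and Y.~Minsky, \emph{Extending pseudo-Anosov maps into compression bodies}, J. Topol. \textbf{6} (2013). Numbering follows arXiv:1011.0021.

\bibitem{BL} I.~Biringer and C.~Lecuire, \emph{Homoclinic leaves, Hausdorff limits and homeomorphisms}, arXiv:2310.18412.

\bibitem{BiS} I.~Biringer and J.~Souto, \emph{Algebraic and geometric convergence of discrete representations into $\PSL_2\BC$}, Geom. Topol. \textbf{14} (2010).

\bibitem{Bonahon} F.~Bonahon, \emph{Cobordism of automorphisms of surfaces}, Ann. Sci. \'Ecole Norm. Sup. \textbf{16} (1983).

\bibitem{BoS} M.~Bonk and O.~Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem{Bowditch} B.~Bowditch, \emph{Tight geodesics in the curve complex}, Invent. Math. \textbf{171} (2008).

\bibitem{CG} A.~Casson and C.~Gordon, \emph{A loop theorem for duality spaces and fibred ribbon knots}, Invent. Math. \textbf{74} (1983).

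\bibitem{CL} A.~Casson and D.~Long, \emph{Algorithmic compression of surface automorphisms}, Invent. Math. \textbf{81} (1985).

\bibitem{Fujiwara} K.~Fujiwara, \emph{The second bounded cohomology of a group acting on a Gromov-hyperbolic space}, Proc. London Math. Soc. \textbf{76} (1998).

\bibitem{Gadre} V.~Gadre, \emph{The limit set of the handlebody set has measure zero}, arXiv:1105.2980.

\bibitem{IS} Y.~Imayoshi and H.~Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, Holomorphic Functions and Moduli II, Springer, 1988.

\bibitem{Ivanov} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, Transl. Math. Monogr. 115, Amer. Math. Soc., 1992.

\bibitem{Johannson} K.~Johannson, \emph{Homotopy equivalences of $3$-manifolds with boundaries}, Lecture Notes in Math. 761, Springer, 1979.

\bibitem{Kerckhoff} S.~Kerckhoff, \emph{The measure of the limit set of the handlebody group}, Topology \textbf{29} (1990).

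\bibitem{KMS} S.~Kerckhoff, H.~Masur and J.~Smillie, \emph{Ergodicity of billiard flows and quadratic differentials}, Ann. of Math. \textbf{124} (1986).

\bibitem{Klarreich} E.~Klarreich, \emph{The boundary at infinity of the curve complex and the relative Teichm\"uller space}, Groups Geom. Dyn. \textbf{16} (2022).

\bibitem{MS} J.~Maher and S.~Schleimer, \emph{The compression body graph has infinite diameter}, Algebr. Geom. Topol. \textbf{21} (2021); arXiv:1803.06065.

\bibitem{MM} H.~Masur and Y.~Minsky, \emph{Geometry of the complex of curves I: Hyperbolicity}, Invent. Math. \textbf{138} (1999).

\bibitem{MT} K.~Matsuzaki and M.~Taniguchi, \emph{Hyperbolic manifolds and Kleinian groups}, Oxford University Press, 1998.

\bibitem{McC1} D.~McCullough, \emph{Mappings of reducible $3$-manifolds}, Banach Center Publ. \textbf{18} (1986).

\bibitem{McC2} D.~McCullough, \emph{Homeomorphisms which are Dehn twists on the boundary}, Algebr. Geom. Topol. \textbf{6} (2006).

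\bibitem{MY} W.~Meeks and S.-T.~Yau, \emph{The equivariant Dehn's lemma and loop theorem}, Comment. Math. Helv. \textbf{56} (1981).

\bibitem{Shiga} H.~Shiga, \emph{On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. \textbf{122} (1997).

\end{thebibliography}

\end{document}
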